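\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{definition}
\newtheorem{xpl}{Example}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}

\title{Fano Cones, $G$-Structures, and Quotient Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

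\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a complex $n$-fold with log terminal singularities. Suppose that the structure group of its smooth locus reduces holomorphically to an irreducible group which does not contain $SL(n,\C)$. We show that $X$ has only quotient singularities, unless the group is of symplectic type, in which case its singularities are cyclic quotients of symplectic singularities. No integrability is assumed. If $X$ is projective and $K_X$ is not nef, then $X$ is a finite quotient of a compact Hermitian symmetric space. This extends the theorem of Hwang and Mok to singular varieties. As an application, we obtain Berger's list for the algebraic holonomy of stable tangent sheaves.
\end{abstract}

\section{Introduction}

How singular can a complex variety be if its smooth locus carries a holomorphic Riemannian metric, or a conformal structure, or a factorization of the tangent bundle as a tensor product? Quotient singularities certainly occur, since a structure with constant coefficients on $\C^n$ can be divided by a finite group of symmetries. Whether anything else occurs is a question about special holonomy. By Berger's theorem \cite{bes}, a locally irreducible K\"ahler metric which is not locally symmetric has restricted holonomy $U(n)$, $SU(n)$ or $Sp(n/2)$. If we complexify a holonomy reduction and forget the metric, we are led to the following notion.

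\begin{defn}
An {\em irreducible $G$-structure} on a normal complex $n$-fold $X$, $n\geq 2$, is a holomorphic reduction of the frame bundle of $X_\reg$ to an algebraic subgroup $G\subsetneq GL(n,\C)$ which contains the scalars and whose Lie algebra acts irreducibly on $\C^n$. It is of {\em symplectic type} if $G$ is the conformal symplectic group, and of {\em finite type} otherwise.
\end{defn}

Requiring $G$ to contain the scalars costs nothing, because they can always be adjoined. Note that no differential equation is imposed on the structure.

On projective manifolds, such structures are rare. Kobayashi and Ochiai \cite{ko} treated K\"ahler-Einstein manifolds. Hwang and Mok \cite{hm} proved, with no metric at all, that a uniruled projective manifold with an irreducible $G$-structure is a Hermitian symmetric space of rank at least two; see also \cite{ye,bm}.

Classification theory, however, takes place among varieties with log terminal singularities, and the problem of extending these theorems to that setting has been solved only in part. When $K_X$ is numerically trivial, the holonomy groups were determined by Greb, Guenancia and Kebekus \cite{ggk}. When $K_X$ is ample, quotients of bounded symmetric domains have been characterized by Patel, Graf, Catanese and Franciosi \cite{pat,gp,cf}. These arguments are global, and rest on canonical metrics or on stability, neither of which is available for a general Fano variety. In positive curvature, quotients of projective space have been characterized under stability and Chern class hypotheses \cite{gkp2}. To our knowledge the higher rank case has remained open, even for conformal structures.

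We will see that the singularities are in fact controlled for a purely local reason:

\begin{main}\label{A}
Let $(X,x)$ be a log terminal singularity with an irreducible $G$-structure. If the structure is of finite type, then $(X,x)$ is a quotient singularity. If it is of symplectic type, then a cyclic quasi-\'etale cover of $(X,x)$ is a symplectic singularity.
\end{main}

Two sharper statements lie behind this. The first, Theorem \ref{conn}, says that a log terminal singularity is a quotient singularity iff its smooth locus admits a holomorphic affine connection. This was known for {\em flat} connections \cite{gkp1}. The second, Theorem \ref{symp}, says that a log terminal singularity with a non-degenerate 2-form is a symplectic cone. For {\em closed} forms this is Kaledin's conjecture, recently proved by Xu and Zhuang \cite{xz} after work of Namikawa and Odaka \cite{no}.

Theorem \ref{A} applies at every step of the minimal model program, and this settles the problem in positive curvature:

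\begin{main}\label{B}
Let $X$ be a projective log terminal variety with an irreducible $G$-structure. If $K_X$ is not nef, then $X\cong S/\Gamma$, where $S$ is an irreducible compact Hermitian symmetric space of rank $\geq 2$ and $\Gamma$ is a finite group acting freely in codimension one.
\end{main}

Under a stability hypothesis, nothing need be assumed about the sign of $K_X$:

\begin{main}\label{C}
Let $X$ be a projective log terminal variety with an irreducible $G$-structure, and suppose that its tangent sheaf is semistable for some polarization. Then either a finite quasi-\'etale cover of $X$ is a symplectic variety, or $X$ is the quotient of a Hermitian symmetric space by a discrete group acting freely in codimension one.
\end{main}

The method comes from LeBrun's work on contact Fano manifolds \cite{leb}. He passed from a K\"ahler-Einstein Fano manifold to its Ricci-flat Calabi cone, and observed that the cotangent bundle of the cone descends to a Hermitian-Einstein jet bundle. The homogeneity of a holomorphic tensor field then decides its fate: one contact structure makes the cone hyper-K\"ahler, and two make it flat. A singularity need not be a cone, but it degenerates to one which is nearly Ricci-flat in an algebraic sense. The plan of transporting a structure to this cone, and then proving that the degeneration is trivial, is due to Namikawa and Odaka \cite{no} and to Xu and Zhuang \cite{xz}, who carried it out for symplectic forms. We rely on the estimates of \cite{xz}. What we add is that connections also survive the degeneration, that the limiting structure is automatically integrable, and that even a non-integrable structure forces the degeneration to be trivial.

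\bigskip
\noindent{\bf Notation.} Varieties are normal and defined over $\C$, and log terminal means Kawamata log terminal with no boundary. A singularity is the analytic germ of an algebraic variety at a point. A finite map is quasi-\'etale if it is \'etale in codimension one. A symplectic variety \cite{beau} is a log terminal variety with a closed non-degenerate 2-form on its smooth locus; the form extends to any resolution by \cite{gkkp}. Stability always means slope stability.

\section{Holomorphic $G$-Structures}

Let $V=\C^n$. The $k$-th prolongation of a Lie algebra $\fg\subset V^*\otimes V$ is
$$\fg^{(k)}=(S^kV^*\otimes\fg)\cap(S^{k+1}V^*\otimes V).$$
If $\fg$ is irreducible and contains the scalars, then $\fg=\C\oplus\fg'$ with $\fg'$ semisimple. In particular, our groups $G$ are reductive.

\begin{xpl}\label{hss}
Let $S$ be an irreducible compact Hermitian symmetric space of rank $\geq 2$. Its holomorphic vector fields form a simple graded Lie algebra $\fs=\fs_{-1}\oplus\fs_0\oplus\fs_1$, and $S$ is the variety of conjugates of the maximal parabolic subalgebra $\fs_0\oplus\fs_1$. Thus $S$ has an irreducible $G$-structure with $V=\fs_{-1}$, $\fg=\fs_0$ and $\fg^{(1)}=\fs_1\cong V^*$. Any structure with this Lie algebra will be called {\em modelled on $S$}. Conformal structures in dimension $\geq 3$ are modelled on quadrics, and tensor product structures on Grassmannians.
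\end{xpl}

\begin{xpl}
The closure of a minimal nilpotent orbit in a simple Lie algebra is a symplectic variety, and it is usually not a quotient singularity \cite{beau}. So the second alternative of Theorem \ref{A} is needed.
\end{xpl}

\begin{xpl}
A cusp of the Baily-Borel compactification of a neat arithmetic quotient of a Lie ball of dimension $\geq 3$ carries a conformal structure. It is log canonical but not log terminal, and hence not a quotient singularity. So Theorem \ref{A} fails for log canonical singularities.
\end{xpl}

The algebra we need is contained in a classical theorem \cite{kn}.

\begin{thm}[Cartan/Kobayashi-Nagano]\label{ckn}
Let $\fg=\C\oplus\fg'$ be irreducible, and neither $\mathfrak{gl}(V)$ nor $\C\oplus\mathfrak{sp}(V)$. Then $\fg^{(2)}=0$ and $(\fg')^{(1)}=0$. Moreover $\fg^{(1)}=0$, unless $\fg$ is one of the algebras of Example \ref{hss}.
\end{thm}

\begin{prop}\label{basic}
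Let $X$ be log terminal.
\begin{itemize}
\item[(i)] An irreducible $G$-structure defined outside an analytic subset of codimension $\geq 2$ extends to $X_\reg$.
\item[(ii)] If $X$ has a structure of finite type, then each point has a neighborhood whose smooth locus admits a holomorphic affine connection.
\item[(iii)] If $X$ is projective and has an irreducible $G$-structure which is not modelled on any $S$, then $K_X$ is numerically trivial.
\end{itemize}
\end{prop}

\begin{proof}
A $G$-structure is a section of a bundle with fiber $GL(V)/G$. This fiber is affine because $G$ is reductive, so (i) is Hartogs' theorem.

Let $G_1\subset GL(V)$ be reductive, with $\fg_1^{(1)}=0$. Changing a $G_1$-connection changes its torsion by an element of the image of $V^*\otimes\fg_1\to\wedge^2V^*\otimes V$, and this map is injective. Fix an invariant complement to the image. Any $G_1$-structure then has a unique holomorphic connection with torsion in that complement, locally and hence globally. Near a point of $X$, a nowhere zero section of some $K_X^m$ reduces $G$ to $G_1=\{g\in G:(\det g)^m=1\}$, whose Lie algebra is $\fg'$. So (ii) follows from Theorem \ref{ckn}.

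In case (iii), we claim that $K_X$ has a holomorphic connection over $X_\reg$. For finite type, take $G_1=G$ above. For symplectic type, we have $n=2k\geq 4$ and a non-degenerate 2-form with values in a line bundle $\Lambda$ satisfying $\Lambda^k\cong K_X^{-1}$. A local frame of $\Lambda$ turns it into an ordinary form $\sigma$, and there is a unique 1-form $\vartheta$ with $d(\sigma^{k-1})=(k-1)\vartheta\wedge\sigma^{k-1}$. Replacing $\sigma$ by $f\sigma$ adds $d\log f$ to $\vartheta$, so we have a connection on $\Lambda$, and the claim follows. Hence $K_X$ has degree zero on every general complete intersection curve. Since ample classes span the N\'eron-Severi space, $K_X\cdot H^{n-1}=K_X^2\cdot H^{n-2}=0$ for $H$ ample, and (iii) follows from the Hodge index theorem.
\end{proof}

A structure modelled on $S$ has no preferred affine connection, but it does have a normal Cartan connection \cite{och}, \cite[\S3.1, \S4.1]{cs}. We will use this fact in the following form.

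\begin{thm}\label{tractor}
A structure modelled on $S$ on a complex manifold $M$ determines, naturally with respect to local isomorphisms,
\begin{itemize}
\item[(i)] a holomorphic bundle $\cA$ of Lie algebras isomorphic to $\fs$, with a holomorphic connection preserving the bracket;
\item[(ii)] a sub-bundle $\cP\subset\cA$ of parabolic subalgebras of type $\fs_0\oplus\fs_1$.
\end{itemize}
Regard $\cP$ as a section of the associated bundle with fiber $S$. Its covariant derivative is an isomorphism $TM\to\cA/\cP$.
\end{thm}

For the rest of this section, $X$ will be a projective variety {\em with quotient singularities} and with a structure modelled on $S$. We regard $X$ as an orbifold whose local groups act freely in codimension one. The structure extends over the orbifold charts by Proposition \ref{basic}(i), so that $\cA$ and $\cP$ are orbifold bundles. By \cite{kv}, there is a finite surjective orbifold map to $X$ from a projective manifold.

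\begin{prop}\label{birat}
A birational map $X\dashrightarrow X'$ between two such varieties which respects their structures is an isomorphism.
\end{prop}

\begin{proof}
Choose a projective manifold $Y$ with generically finite surjective orbifold maps $p:Y\to X$ and $q:Y\to X'$ which commute with the given map. On a Zariski open subset of $Y$ we have a parallel isomorphism $p^*\cA\to q^*\cA'$. On a disk transverse to the complement, it solves a linear differential equation with holomorphic coefficients. It therefore extends to all of $Y$, as does its inverse. By continuity it takes $p^*\cP$ to $q^*\cP'$, and so induces an isomorphism $p^*TX\to q^*TX'$ which takes $dp$ to $dq$. Thus $p$ and $q$ contract the same curves. Both projections of the graph of the birational map are therefore finite, and they are isomorphisms by Zariski's main theorem.
\end{proof}

\begin{prop}\label{fano}
Suppose that $X$ has a fibration, possibly over a point, whose general fiber $F$ is a Fano variety of positive dimension. Then $X\cong S/\Gamma$, where $\Gamma$ is finite and acts freely in codimension one.
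\end{prop}

\begin{proof}
The set $F^\circ=F\cap X_\reg$ is smooth, has trivial normal bundle $\nu$, and has complement of codimension $\geq 2$ in $F$. Since $F$ is a log terminal Fano variety, $\pi_1(F^\circ)$ is finite \cite{braun}, and $\mu_{\min}(TF)>0$ for any polarization \cite{ou}, \cite[\S2]{hor}.

Let $\cB$ be the first term of the Harder-Narasimhan filtration of $\cA|_F$. Its second fundamental form $TF\otimes\cB\to\cA/\cB$ vanishes by comparison of slopes. So $\cB$ inherits a connection, and has degree zero, as does $\cA|_F$. Hence $\cA|_F$ is semistable, and its curvature $\wedge^2TF\otimes\cA\to\cA$ vanishes, again by comparison of slopes.

On the universal cover $\tilde F$ of $F^\circ$, the bundle $\cA$ is thus trivial, and $\cP$ defines an immersion $\phi:\tilde F\to S$ with normal bundle $\nu$. Holomorphic functions on $\tilde F$ are constant, because $\tilde F$ has a normal compactification with boundary of codimension $\geq 2$. So an element of $\fs$ which is tangent to $\phi$ at one point is tangent to it everywhere. These elements form a subalgebra of codimension $\operatorname{rank}\nu$, which strictly contains the isotropy algebra of a point. Since the latter is maximal, $\nu=0$ and $X=F$.

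The connection on $\cA$ is therefore flat, and the orbifold universal cover of $X$ is compact. The sub-bundle $\cP$ maps this cover to $S$ by a local biholomorphism. As $S$ is simply connected, the map is an isomorphism.
\end{proof}

\begin{rmk}
For manifolds, conclusions of this kind are usually reached by restricting $\cA$ to rational curves \cite{hm,bm}. We have used slopes instead, so as not to need rational curves in the smooth locus.
\end{rmk}

The next argument adapts Simpson's approach to uniformization \cite{simp}.

\begin{prop}\label{ample}
Suppose that $TX$ is semistable for an ample divisor $H$, and that $K_X\cdot H^{n-1}>0$. Then $K_X$ is ample.
\end{prop}

\begin{proof}
Let $f:Y\to X$ be a finite surjective orbifold map from a projective manifold, polarized by $f^*H$. The parabolic sub-bundle and its nilradical filter $f^*\cA$, with graded pieces $\cA_{-1}=f^*TX$, $\cA_0$ and $\cA_1=f^*T^*X$. Here $\cA_0$ is a direct summand of $\operatorname{End}(f^*TX)$. So $\cA_j$ is semistable of slope $j\mu$, for some $\mu>0$. The formula $\theta_v=\ad(df(v))$ makes $\bigoplus\cA_j$ a system of Hodge bundles. Its rational Chern classes vanish, because $f^*\cA$ has a holomorphic connection.

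We claim that this system is stable. Let $\cB$ be a $\theta$-invariant subsheaf of intermediate rank. Passing to its associated graded sheaf, we may assume that $\cB=\bigoplus\cB_j$. If $r_j$ is the rank of $\cB_j$, then $\deg\cB\leq\mu(r_1-r_{-1})$. The general fiber $B\subset\fs$ of $\cB$ is invariant under $\ad\fs_{-1}$. Give $\fs$ the Hermitian product coming from a compact real form adapted to the grading, and let $e_i$ be an orthonormal basis of $\fs_{-1}$. The adjoint of $\ad e_i$ lies in $\ad\fs_1$, and $\sum[(\ad e_i)^*,\ad e_i]$ acts on $\fs_j$ as $cj$, for some $c>0$. Its trace over $B$ is
$$c(r_1-r_{-1})=-\sum\|b_i\|^2,$$
where $b_i:B^\perp\to B$ is the off-diagonal block of $\ad e_i$. If all the $b_i$ vanished, $B$ would be invariant under $\fs_1$ as well, and so would be an ideal of $\fs$. Hence $\deg\cB<0$, as claimed.

By \cite[Theorem 1 and \S8]{simp}, the system therefore comes from a polarized complex variation of Hodge structure. The Hodge metric on $\det\cA_1=f^*K_X$ has curvature $v\mapsto\|\theta_v|_{\cA_1}\|^2$, which is positive whenever $df(v)\neq 0$. Since $f$ is finite, this semipositive form is positive definite at the general point of every subvariety of $Y$. The Nakai-Moishezon criterion now shows that $f^*K_X$ is ample, and hence so is $K_X$.
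\end{proof}

\section{Singularities and Einstein Metrics}

It remains to show that the hypothesis of quotient singularities is automatic. We begin by recalling the mechanism of \cite{leb} in the smooth case.

Let $D$ be a K\"ahler-Einstein Fano manifold of dimension $n-1$, let $L$ be a line bundle with $K_D^{-1}=L^A$, $A>0$, and let $W$ be the corresponding affine cone. Say that a tensor field $\tau$ on $W_\reg$ has {\em weight} $k$ if the action of $\lambda\in\C^\times$ pulls it back to $\lambda^k\tau$. The radius $r$ of Calabi's Ricci-flat metric scales by $|\lambda|^{A/n}$. So a non-zero holomorphic covariant $p$-tensor of weight $k$ has norm homogeneous of degree $a=kn/A-p$ in $r$. By Bochner's formula, $\log|\tau|$ is subharmonic. At a maximum of $|\tau|$ on the link $r=1$, its Laplacian is at most $(2n-2)a$. Hence $k\geq pA/n$. On $D$, this inequality reflects the semistability of $L^{-1}\otimes J^1L$ \cite{leb,tian}, and in that form it persists in the presence of singularities.

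Now let $(X,x)$ be a log terminal singularity of dimension $n\geq 2$, with $X=\Spec R$. A {\em Koll\'ar component} is the exceptional divisor $D$ of a purely log terminal blow-up of $x$; we refer to \cite[\S2]{xz} for the standard facts which follow. Let $A>0$ be the log discrepancy of $D$, and let $\fa_k\subset R$ be the ideal of functions vanishing to order $\geq k$ along $D$. The ring
$$\cR=\bigoplus_{k\in\mathbb{Z}}t^{-k}\fa_k$$
is finitely generated. We give its $k$-th summand weight $k$, so that {\em $t$ has weight $-1$}. Then $t:\cX=\Spec\cR\to\C$ is flat, equals $X\times\C^\times$ over $\C^\times$, and has as central fiber the log terminal cone
$$W=\Spec\bigoplus_{k\geq 0}\fa_k/\fa_{k+1}.$$
Put $U=W_\reg$, and let $\cX^\circ=U\cup(X_\reg\times\C^\times)$ be the locus where $t$ is smooth. A non-zero algebraic tensor field on $X_\reg$ pulls back to $t^k\tau$, where $\tau$ is a relative tensor field on $\cX^\circ$ which does not vanish identically on $U$. The {\em initial term} $\tau|_U$ has weight $k$.

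Adjunction makes $D$ a log Fano pair $(D,\Delta)$, with $-(K_D+\Delta)\sim_{\mathbb{Q}}AL$ for $L=-D|_D$. Outside codimension two, $W\setminus 0$ is the $\C^\times$-bundle of $L^{-1}$ over the orbifold $(D,\Delta)$. Let $\delta$ be the minimum of $1$ and the stability threshold of $(D,\Delta)$, so that $\delta=1$ iff the pair is K-semistable.

\begin{thm}[Xu-Zhuang]\label{xz}
Every log terminal singularity has Koll\'ar components with $\delta$ arbitrarily close to $1$. Given a non-degenerate algebraic 2-form on $X_\reg$, they can be chosen so that its initial term is non-degenerate on $U$.
\end{thm}

Both assertions hold for the components which approximate the minimizer of the normalized volume; see \cite[Theorem 1.1, \S2 and \S5]{xz}. The following is the tensor version of the estimate for differential forms in \cite[Theorem 1.6]{xz}, and has the same proof.

\begin{prop}\label{weight}
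A non-zero covariant $p$-tensor of weight $k$ on $U$ satisfies $k\geq\delta pA/n$. If $\delta>n/(n+1)$ and $p\geq 2$, then $(T^*U)^{\otimes p}\otimes TU$ has no non-zero section of weight $\leq 0$.
\end{prop}

\begin{proof}
The cotangent bundle of $W\setminus 0$ descends to the orbifold sheaf $\cE=L^{-1}\otimes J^1L$. This is the canonical extension
$$0\to\Omega^1_{(D,\Delta)}\to\cE\to\cO\to 0$$
with class $c_1(L)$. By \cite[Theorem 1.8]{lxz}, there is an effective $\Delta'\sim_{\mathbb{Q}}(1-\delta)AL$ for which $(D,\Delta+\Delta')$ is K-semistable. The canonical extension $\cE'$ of a K-semistable log Fano pair is semistable, by Guenancia's appendix to \cite{xz}, which extends \cite{tian,dgp}. On a finite cover adapted to both boundaries, $\cE$ is a subsheaf of $\cE'$, and $\cE'$ has slope $-(\delta A/n)\deg L$ with respect to $L$. A covariant $p$-tensor of weight $k$ gives a section of the reflexive hull of $(\cE')^{\otimes p}\otimes L^k$. This sheaf is semistable, so a non-zero section forces $k\geq\delta pA/n$.

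For the second assertion, write $TU=\wedge^{n-1}T^*U\otimes K_U^{-1}$. For suitable $m$, the bundle $K_U^m$ has a nowhere zero section of weight $mA$. A non-zero section of $(T^*U)^{\otimes p}\otimes TU$ of weight $k$ therefore yields a covariant $m(p+n-1)$-tensor of weight $m(k+A)$. Hence $k+A\geq\delta(n+1)A/n>A$.
\end{proof}

We will also need a way back from $W$ to $X$. Cohomology below is algebraic, and the Lie derivative along a class in $H^1(U,TU)$ is computed on \v{C}ech cocycles. Recall that the Lie derivative of a connection is a tensor field.

\begin{prop}\label{rigid}
Let $\psi$ be a relative tensor field or a relative affine connection on $\cX^\circ$, and let $\psi_0=\psi|_U$. If the germs $(X,x)$ and $(W,0)$ are not isomorphic, there is a non-zero class $\kappa\in H^1(U,TU)$ of positive weight such that
\begin{itemize}
\item[(i)] the class $\pounds_\kappa\psi_0$ vanishes;
\item[(ii)] the class $\kappa(f)\in H^1(U,\cO)$ vanishes for every $f\in\cO(W)$.
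\end{itemize}
\end{prop}

\begin{proof}
Let $U_k\subset\cX^\circ$ be the subscheme $t^k=0$. Since $W$ is normal and $t$ is flat, induction on $k$ gives $H^0(U_k,\cO)=\cR/t^k\cR$.

Suppose that we have a $\C^\times$-equivariant trivialization of $U_k$ over $\C[t]/t^k$, as we do for $k=1$. Cover $U$ by invariant affine open sets $U_\alpha$. By smoothness, the trivialization lifts to $U_{k+1}$ over each $U_\alpha$. The lifts can be chosen equivariant, since they form an affine space on which $\C^\times$ acts algebraically. On overlaps they differ by $1+t^k\kappa_{\alpha\beta}$, where $\kappa_{\alpha\beta}$ is a cocycle of vector fields of weight $k$. In these trivializations,
$$\psi=\psi_0+t\psi_1+\cdots+t^{k-1}\psi_{k-1}+t^k\psi_{k,\alpha},$$
where only the last coefficient depends on $\alpha$. Comparing on overlaps gives $\psi_{k,\alpha}-\psi_{k,\beta}=\pounds_{\kappa_{\alpha\beta}}\psi_0$. So the class $\kappa$ satisfies (i). Every $f\in\cO(W)$ lifts to $\cR$, and the same computation for a lift gives (ii). If $\kappa\neq 0$, we are done. If $\kappa=0$, the local lifts can be corrected by vector fields of weight $k$ so that they patch, and we continue.

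If this process never stops, we obtain compatible graded isomorphisms $\cR/t^k\cR\cong\cO(W)[t]/t^k$. Their parts of weight zero are isomorphisms
$$R/\fa_k\cong\cO(W)/\cO(W)_{\geq k}.$$
By finite generation, these two filtrations are cofinal with the powers of the maximal ideals. So the completed local rings are isomorphic, and the germs are isomorphic by Artin's theorem \cite{artin}.
\end{proof}

\begin{thm}\label{conn}
A log terminal singularity $(X,x)$ is a quotient singularity iff $X_\reg$ admits a holomorphic affine connection near $x$.
\end{thm}

\begin{proof}
A quotient singularity is $\C^n/\Gamma$ for a linear group $\Gamma$ acting freely in codimension one, and the standard connection descends to its smooth locus.

Conversely, a connection on $X_\reg$ is a right inverse of the natural map from the reflexive hull of the 1-jet sheaf of $TX$ to $TX$. If one exists over the analytic local ring, then one exists over the algebraic local ring, by faithful flatness. After shrinking $X$, we may thus assume that $X_\reg$ has an algebraic connection $\nabla$. Choose a Koll\'ar component with $\delta>n/(n+1)$, and regard $\nabla$ as an invariant relative connection on $X_\reg\times\C^\times$.

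Locally on $\cX^\circ$, we can compare $\nabla$ with a regular relative connection. If the difference had a pole of order $k>0$ along $U$, its leading coefficient would not depend on the connection chosen for comparison. It would thus be a non-zero section of $(T^*U)^{\otimes 2}\otimes TU$ of weight $-k$, contradicting Proposition \ref{weight}. So $\nabla$ extends to $\cX^\circ$, and restricts to an invariant connection $\nabla_0$ on $U$. The torsion and curvature of $\nabla_0$ have weight zero, so the same proposition shows that both vanish.

The group $\pi_1(U)$ is the regional fundamental group of the vertex, and so is finite \cite{braun}. Let $\tilde U$ be the universal cover, and let $\tilde W$ be the normalization of $W$ in $\tilde U$. Then $\tilde W$ is affine and log terminal, and parallel vector fields trivialize its tangent sheaf. Hence $\tilde W$ is smooth \cite[Theorem 6.1]{gkkp}, and $(W,0)$ is a quotient singularity.

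We claim that, for any algebraic vector bundle $E$ with connection on $\tilde U$, the map
$$\nabla:H^1(\tilde U,E)\to H^1(\tilde U,T^*\tilde U\otimes E)$$
is injective. Let $\nabla e=0$, and let $I\subset\cO(\tilde W)$ be the annihilator of $e$. If $f\neq 0$ vanishes on $\tilde W\setminus\tilde U$, then $\tilde U\cap\{f\neq 0\}$ is affine, so a power of $f$ kills $e$. Thus $I\neq 0$. If $g\in I$ and $v$ is a vector field on $\tilde W$, then $(vg)e=\nabla_v(ge)-g\nabla_ve=0$. So $I$ is stable under all derivations. Since $\tilde W$ is smooth and connected, $I$ is the unit ideal, and $e=0$.

Finally, suppose that $\kappa\in H^1(U,TU)$ satisfies $\pounds_\kappa\nabla_0=0$. Because $\nabla_0$ is flat and torsion-free, $\pounds_v\nabla_0=\nabla_0\nabla_0v$ for every local vector field $v$. Applying the claim twice shows that $\kappa$ pulls back to zero on $\tilde U$, and taking the trace gives $\kappa=0$. Proposition \ref{rigid} now shows that $(X,x)\cong(W,0)$.
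\end{proof}

\begin{thm}\label{symp}
Let $(X,x)$ be a log terminal singularity whose smooth locus carries a non-degenerate holomorphic 2-form $\sigma$, not necessarily closed. Then $(X,x)$ is isomorphic to the vertex of a conical symplectic variety.
\end{thm}

\begin{proof}
Non-degeneracy means that $\sigma^{n/2}$ generates the canonical sheaf at $x$. This depends only on the class of $\sigma$ modulo $\mathfrak{m}_x\Omega^{[2]}_X$, so we may assume that $\sigma$ is algebraic. By Theorem \ref{xz}, choose a Koll\'ar component with $\delta>2/3$ for which the initial term $\sigma_0$ is non-degenerate. Since $\sigma_0^{n/2}$ has weight $A$, the form $\sigma_0$ has weight $w=2A/n$. So does $d\sigma_0$. But $w<3\delta A/n$, so $d\sigma_0=0$ by Proposition \ref{weight}. Thus $W$ is a conical symplectic variety.

Suppose that $(X,x)\not\cong(W,0)$, and apply Proposition \ref{rigid} to $\psi=t^{-w}\sigma$. We obtain a class $\kappa\neq 0$ of weight $k>0$, and local 2-forms $\beta_\alpha$ of weight $k+w$ with $\beta_\alpha-\beta_{\alpha'}=\pounds_{\kappa_{\alpha\alpha'}}\sigma_0$. The forms $d\beta_\alpha$ patch to a closed 3-form on $U$ of non-zero weight. By Cartan's formula for the Euler field, this is the differential of a global 2-form of the same weight. Subtracting the latter, we may assume that each $\beta_\alpha$ is closed.

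Let $\epsilon$ have weight $-k$ and square zero. The transition maps $1+\epsilon\kappa_{\alpha\alpha'}$ define a first order deformation of $U$, on which the forms $\sigma_0+\epsilon\beta_\alpha$ patch to a relative symplectic form of weight $w$. By Proposition \ref{rigid}(ii), every function on $W$ lifts to this deformation. Its ring of global functions is therefore a flat, $\C^\times$-equivariant Poisson deformation of $W$.

By a theorem of Namikawa \cite[\S5]{nam1}, \cite[\S3]{nam2}, the cone $W$ has an equivariant universal Poisson deformation, whose base is an affine space with coordinates of {\em positive} weight. Since $\epsilon$ has negative weight, the classifying map is zero. So the deformation is trivial and $\kappa=0$, a contradiction.
\end{proof}

\begin{rmk}
The comparison of signs in the last paragraph is the rigidity argument of \cite{no}. By Odaka's theorem \cite{oda}, the singularity in Theorem \ref{symp} is even a hyper-K\"ahler cone. The two outcomes, flat and hyper-K\"ahler, are thus the same as in \cite{leb}.
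\end{rmk}

\setcounter{main}{0}
\begin{main}
Let $(X,x)$ be a log terminal singularity with an irreducible $G$-structure. If the structure is of finite type, then $(X,x)$ is a quotient singularity. If it is of symplectic type, then a cyclic quasi-\'etale cover of $(X,x)$ is a symplectic singularity.
\end{main}

\begin{proof}
For finite type, combine Proposition \ref{basic}(ii) with Theorem \ref{conn}. For symplectic type, the line bundle $\Lambda$ in which the 2-form takes its values is a root of $K_X^{-1}$, and so is torsion near $x$. It becomes trivial on a cyclic quasi-\'etale cover, which is again log terminal. This cover is the germ of an algebraic variety, because for the inclusion $j:X_\reg\to X$ the stalks of $R^1j_*(\mathbb{Z}/m)$ agree in the \'etale and classical topologies. Now apply Theorem \ref{symp}.
\end{proof}

\begin{main}
Let $X$ be a projective log terminal variety with an irreducible $G$-structure. If $K_X$ is not nef, then $X\cong S/\Gamma$, where $S$ is an irreducible compact Hermitian symmetric space of rank $\geq 2$ and $\Gamma$ is a finite group acting freely in codimension one.
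\end{main}

\begin{proof}
By Proposition \ref{basic}(iii), the structure is modelled on some $S$. By Theorem \ref{A}, the variety $X$ has quotient singularities, and in particular is $\mathbb{Q}$-factorial. Contract a $K_X$-negative extremal ray.

Suppose that the contraction is birational. Let $X'$ be its target if it is divisorial, and its flip \cite{bchm} if it is small. Then $X'$ is projective and log terminal, and outside codimension two it is isomorphic to an open subset of $X$. So it inherits the structure by Proposition \ref{basic}(i), and has quotient singularities by Theorem \ref{A}. Proposition \ref{birat} now says that $X\dashrightarrow X'$ is an isomorphism, which is absurd. The contraction is therefore a fibration with Fano general fiber of positive dimension, and Proposition \ref{fano} applies.
\end{proof}

\begin{cor}
Let $X$ be a log terminal Fano variety with a K\"ahler-Einstein metric whose restricted holonomy on $X_\reg$ is irreducible. Then either this holonomy group is $U(n)$, or $X\cong S/\Gamma$ as in Theorem \ref{B}.
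\end{cor}

\begin{proof}
Let $G$ be the normalizer of the complexified holonomy algebra. Since the Levi-Civita connection is the Chern connection, parallel transport defines a holomorphic $G$-structure. The Ricci curvature is non-zero, so the holonomy is not $SU(n)$. If it is not $U(n)$ either, then $G\neq GL(n,\C)$, and Theorem \ref{B} applies.
\end{proof}

\begin{main}
Let $X$ be a projective log terminal variety with an irreducible $G$-structure, and suppose that its tangent sheaf is semistable for some polarization. Then either a finite quasi-\'etale cover of $X$ is a symplectic variety, or $X$ is the quotient of a Hermitian symmetric space by a discrete group acting freely in codimension one.
\end{main}

\begin{proof}
For symplectic type, $K_X$ is numerically trivial by Proposition \ref{basic}(iii), and hence torsion \cite[V.4.9]{nak}. So $\Lambda$ becomes trivial on a finite quasi-\'etale cover. The resulting 2-form is closed, because it extends to a projective resolution \cite{gkkp}.

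For finite type, $X$ is an orbifold by Theorem \ref{A}, and by Theorem \ref{B} we may assume that $K_X$ is nef. If $K_X$ is not numerically trivial, then it has positive degree and the structure is modelled on some $S$. In that case $K_X$ is ample by Proposition \ref{ample}. Either way, the Aubin-Yau theorems provide an orbifold K\"ahler-Einstein metric \cite{faulk}.

We finish as in the smooth case \cite{ko}. Embed the affine variety $GL(V)/G$ equivariantly in a representation of $PGL(V)$. The structure becomes a holomorphic section of the associated bundle, whose mean curvature vanishes by the Einstein condition. By Bochner's formula this section is parallel, so the holonomy group lies in $G$. A local de Rham factor which is not symmetric has holonomy $U(k)$, $SU(k)$ or $Sp(k)$, by Berger's theorem. The complexification of each of these Lie algebras contains an endomorphism $\alpha\otimes v$ of rank one. But then $\alpha^3\otimes v\in\fg^{(2)}$, contradicting Theorem \ref{ckn}. So $X$ is a compact locally symmetric K\"ahler orbifold, and the developing map identifies its orbifold universal cover with a Hermitian symmetric space.
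\end{proof}

Our last application concerns the algebraic holonomy group which Balaji and Koll\'ar \cite{bk} attach to a stable reflexive sheaf. We need only that the structure group of the sheaf reduces to it outside codimension two. Adjoining the scalars and applying Theorem \ref{C}, we recover Berger's list:

\begin{cor}
Let $X$ be a projective log terminal $n$-fold whose tangent sheaf is stable for some polarization, and suppose that the identity component of its algebraic holonomy group is irreducible. Then one of the following holds:
\begin{itemize}
\item[(a)] the group contains $SL(n,\C)$;
\item[(b)] a finite quasi-\'etale cover of $X$ is a symplectic variety;
\item[(c)] $X$ is a locally Hermitian symmetric orbifold.
\end{itemize}
\end{cor}

\begin{rmk}
Theorems \ref{B} and \ref{C} do not classify structures on varieties with $K_X$ nef whose tangent sheaf is unstable for every polarization. As far as we know, that case is open even for manifolds; conformal threefolds are treated in \cite{jr}. For structures of finite type, Theorem \ref{A} reduces it to a question about orbifolds.
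\end{rmk}

\end{document}
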